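\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Large deviations and droplet shapes of random interfaces\\ on an attractive substrate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study random interfaces of gradient type over $\Z^d$ that are pinned by a flat substrate, with or without a hard wall. The aim is to derive the sharp-interface energy of partial wetting from the Gibbs measure. In every dimension we prove a large deviation principle for the rescaled height, whose rate functional is the integral of the surface tension minus a multiple of the dry area. Heights may be real or integer, and the interaction need be neither Gaussian nor convex. In particular the solid-on-solid model is covered at all temperatures. Throughout the partial wetting regime, an interface conditioned to enclose a macroscopic volume is then shown to form a single droplet of Winterbottom shape, and its microscopic wetted region converges to the base of that droplet. For two harmonic layers we recover the Neumann triangle.
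\end{abstract}

\section{Introduction}

A liquid that wets a solid only partially collects into droplets. These meet the solid at a definite angle and leave the rest of it covered by a microscopically thin layer. On the macroscopic scale the shape is given by the construction of Winterbottom \cite{Wi}, and it is a basic task of statistical mechanics to derive this construction from a microscopic model. For Ising ferromagnets such a derivation can be found in Bodineau et al.~\cite{BIV}.

The present study concerns effective interface models, in which the surface is the graph of a random function on $\Z^d$. The best known examples are the harmonic crystal, the Ginzburg--Landau models, the discrete Gaussian model and the solid-on-solid (SOS) model, see the review by Velenik \cite{Ve}. As long as the substrate does not attract the interface, their macroscopic behaviour is well understood. Large deviations and droplet shapes were obtained by Ben Arous \& Deuschel \cite{BD} for the harmonic crystal and by Deuschel et al.~\cite{DGI} for uniformly convex interactions. Large deviation principles for more general gradient fields are due to Sheffield \cite{Sh} and Koteck\'y \& Luckhaus \cite{KL}.

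With an attractive substrate, the probability of a macroscopic profile $h$ in a domain of size $N$ is expected to be governed, on the exponential scale $N^d$, by the functional
\begin{equation}\label{intro}
\int_\Omega\sigma(\nabla h)\,dy-\tau\,|\{h=0\}| .
\end{equation}
Here $\sigma$ is the surface tension and $\tau$ the free energy gained by binding to the substrate. For $d=1$ the droplet was treated by De Coninck et al.~\cite{DDR}. Funaki \& Sakagawa \cite{FS} derived free boundary problems in all dimensions for weak potentials that interpolate between two values at $\pm\infty$, but their large deviation principle for $\delta$-pinning is confined to $d=1$. In higher dimensions the closest results are Gaussian and rest on random walk representations. Bolthausen \& Ioffe \cite{BI} obtained the Winterbottom shape for the pinned harmonic crystal in $d=2$. Bolthausen et al.~\cite{BCF} proved a large deviation type estimate for the concentration of the same field near the minimizers of \eqref{intro}, on a cylinder in $d\ge3$. For strong pinning they also decided between two competing minimizers. To our knowledge, the full large deviation principle has remained open for $d\ge2$. The same is true of the Winterbottom construction in these dimensions for non-Gaussian interactions and for integer heights. We settle both problems.

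We are guided by the work of Jachalski et al.~\cite{JHKPW} on a deterministic energy for two liquid films. They show that a potential whose well lies at a microscopic film thickness $\varepsilon$ $\Gamma$-converges to a multiple of the wetted area. One half of their argument is Chebyshev's inequality: a function close to $h$ can be of microscopic size on little more than $\{h=0\}$. The other half is a recovery sequence that places the dry part of $h$ exactly in the well. The droplet is then identified by an isoperimetric argument for the film thickness. We carry this scheme over to Gibbs measures, with $\varepsilon=1/N$. The depth of the well becomes a free energy, and Chebyshev's inequality shows that contacts underneath the droplet are so sparse that they can be removed at negligible cost in energy and entropy. No correlation inequality and no uniqueness of Gibbs states is needed.

After formulating the model in Section 2, we construct $\sigma$ and $\tau$ in Section 3. In Section 4 we prove the large deviation principle (Theorem \ref{thm:ldp}) and identify the microscopic wetted region. There we combine the scheme above with the blow-up method of Fonseca \& M\"uller \cite{FM2} and with a change of boundary values modelled on the interpolation lemma of \cite{KL}, which in turn goes back to De Giorgi's slicing argument. Finally, Section 5 contains the Winterbottom construction (Theorem \ref{thm:drop}) and a microscopic derivation of the two-layer contact angles of \cite{JHKPW}.

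\section{Formulation}

Let $d\ge1$. The heights take values in $S=\R$ or $S=\Z$, and $\lambda$ denotes Lebesgue or counting measure, respectively. The interaction is an even Borel function $V:\R\to[0,\infty)$ such that, for some $p\ge1$ and $c_0,C_0>0$,
\begin{equation}\label{V}
V(t)\ge c_0|t|^p,\qquad |V(t+r)-V(t)|\le C_0(1+|t|^{p-1})\quad\text{for }|r|\le1 .
\end{equation}
If $p=1$ we also assume that $V(t)/|t|$ has a limit $\beta$ as $|t|\to\infty$. Note that $V(t)\le C(1+|t|^p)$. The assumptions cover $V(t)=\beta|t|^p$ for all $\beta>0$ and $p\ge1$. Since constants may be added to $V$, they also cover non-convex interactions such as $(t^2-1)^2$.

The substrate is described by a locally finite measure $\mu$ on $S$. Let $T=\R$ (pinning) or $T=[0,\infty)$ (wetting). We assume that $\mu$ is carried by $T$ and that, for some $t_0$,
\begin{equation}\label{mu}
\mu=e^{-U}\lambda\ \text{ on }T\cap\{|t|>t_0\},\qquad U(t)\to0\ \text{ as }|t|\to\infty\text{ in }T.
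\end{equation}
Examples are $\lambda+\epsilon\delta_0$, the hard wall $1_{\{t\ge0\}}\lambda+\epsilon\delta_0$, square wells, and potentials of Lennard-Jones type. The choice $\mu=\lambda$, $T=\R$ is allowed.

Below, $m$ stands for either $\mu$ or $\lambda$. By \eqref{mu} we can fix $L\ge1$ such that $\mu([t,t+L])\ge1$ for all $t\in T$. The same bound holds for $\lambda$ and all $t\in\R$. The masses of unit intervals are bounded, so for each $\gamma>0$ there is $b_\gamma\ge1$ with
\[
\int e^{-\gamma V(t-t')}\,m(dt)\le b_\gamma\qquad\text{for all }t'\in\R .
\]

For a finite set $\Lambda\subset\Z^d$, let $H_\Lambda(\phi)$ be the sum of $V(\phi_x-\phi_{x'})$ over the nearest-neighbour bonds that meet $\Lambda$. Let $H^\circ_\Lambda(\phi)$ be the sum over the bonds inside $\Lambda$.

Fix a bounded Lipschitz domain $\Omega\subset\R^d$, an open ball $B\supset\overline\Omega$ and a Lipschitz function $g:\R^d\to T$. Put $\Omega_N=N\Omega\cap\Z^d$ and $\phi_x=Ng(x/N)$ for $x\notin\Omega_N$. The weight of an event $E$ and its probability are
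\begin{equation}\label{gibbs}
Z_N(E)=\int_Ee^{-H_{\Omega_N}(\phi)}\prod_{x\in\Omega_N}\mu(d\phi_x),\qquad P_N(E)=Z_N(E)/Z_N,
\end{equation}
where $Z_N$ is the total weight. The macroscopic profile is $h^N(y)=\phi_{\lfloor Ny\rfloor}/N$. We regard it as an element of $L^p(B)$, whose norm is written $\|\cdot\|$.

Two elementary estimates will be used throughout.

\begin{lemma}\label{lem:basic}
Let $H$ be the energy of a finite set of bonds.
\begin{itemize}
\item[(a)] Suppose that every site of $\Lambda$ is connected by these bonds to a site outside $\Lambda$, and that the heights outside $\Lambda$ are fixed. Then
\[
\int e^{-\gamma H}\,dm^\Lambda\le b_\gamma^{|\Lambda|},\qquad \int_{\{H>K'\}}e^{-H}\,dm^\Lambda\le e^{-K'/2}\,b_{1/2}^{|\Lambda|}.
\]
\item[(b)] If the increments of $\phi$ and $\phi'$ differ on at most $n$ of the bonds, and by at most $R$, then
\[
|H(\phi')-H(\phi)|\le C_R\bigl(n+n^{1/p}H(\phi)^{1-1/p}\bigr).
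\]
\end{itemize}
\end{lemma}

\begin{proof}
For the first bound in (a), keep only the bonds of a spanning forest rooted outside $\Lambda$ and integrate starting from the leaves. The second bound follows by taking $\gamma=1/2$. For (b), iterate the second condition in \eqref{V}, and then use H\"older's inequality and the first condition.
\end{proof}

\section{Free energies and existence of the surface tension}

Let $\Lambda_\ell=\{1,\dots,\ell\}^d$. For an affine function $a$ let $Z^m_\ell(a)=\int e^{-H_{\Lambda_\ell}}dm^{\Lambda_\ell}$, with $\phi=a$ outside $\Lambda_\ell$. Define
\[
\sigma_\ell(u)=-\ell^{-d}\log Z_\ell^\lambda(x\mapsto u\cdot x),\qquad s_\ell=-\ell^{-d}\log Z^\mu_\ell(0).
\]
If $V^{**}$ denotes the convex envelope of $V$, then for $0<\gamma<1$
\begin{equation}\label{growth}
(1-\gamma)\sum_{i=1}^dV^{**}(u_i)-\log b_\gamma\le\sigma_\ell(u)\le\Bigl(1+\frac1\ell\Bigr)\sum_{i=1}^d\sup_{|r|\le L}V(u_i+r).
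\end{equation}
The left inequality follows from Jensen's inequality along lattice lines and Lemma \ref{lem:basic}(a). The right one follows by restricting $\phi_x$ to $[u\cdot x,u\cdot x+L]$. In the same way $|s_\ell|\le C$.

\begin{lemma}\label{lem:block}
Let $(m,a)$ be either $(\mu,0)$ or $(\lambda,a)$ with $|\nabla a|\le M$. There are $C=C(M)$ and $R=R(M,\ell)$ such that, for all boundary values within $L+1$ of $a$,
\[
\int_{\{|\phi-a|\le R\text{ on }\Lambda_\ell\}}e^{-H_{\Lambda_\ell}}\,dm^{\Lambda_\ell}\ge e^{-C\ell^{d-1/p}}Z^m_\ell(a).
\]
Moreover $|\log Z^\lambda_\ell(a)+\ell^d\sigma_\ell(\nabla a)|\le C\ell^{d-1/p}$.
\end{lemma}

\begin{proof}
We have $Z^m_\ell(a)\ge e^{-C\ell^d}$. By Lemma \ref{lem:basic}(a) there is therefore $K=K(M)$ such that the configurations with energy at most $K\ell^d$, for boundary values $a$, carry half of $Z^m_\ell(a)$. Their increments are bounded in terms of $K$ and $\ell$, hence so is $|\phi-a|$. Changing the boundary values affects $2d\ell^{d-1}$ bonds and, by Lemma \ref{lem:basic}(b), raises their energy by at most $C\ell^{d-1/p}$. For the last claim, shift all heights by an integer so that $|a(0)|\le1$, and apply the first claim in both directions.
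\end{proof}

The next estimate gives both the existence of the free energies and the lower large deviation bound.

\begin{proposition}\label{prop:lower}
Let $h:\R^d\to T$ be Lipschitz with $h=g$ outside $\Omega$. There is $C$ such that for all $\ell$ and all $\kappa>0$
\[
\liminf_{N\to\infty}N^{-d}\log Z_N(\|h^N-h\|<\kappa)\ge-\int_{\Omega\cap\{h\ne0\}}\sigma_\ell(\nabla h)\,dy-s_\ell|\Omega\cap\{h=0\}|-C\ell^{-1/p}.
\]
\end{proposition}

\begin{proof}
Fix $\eta>0$. Recall that $\nabla h=0$ a.e.\ on $\{h=0\}$. By the theorems of Rademacher and Egorov there are compact sets $G_1\subset\Omega\cap\{h\neq0\}$ and $G_0\subset\Omega\cap\{h=0,\nabla h=0\}$ such that $h$ is uniformly differentiable on $G=G_0\cup G_1$ and $|\Omega\setminus G|<\eta$.

Tile $\Z^d$ by translates of $\{0,\dots,\ell\}^d$. Each tile contains a translate of $\Lambda_\ell$, called its block, and different blocks are not adjacent. Call a block active if the union $Q$ of the rescaled cells of its tile meets $G$ in positive measure. For large $N$ such a $Q$ lies in $\Omega$ and meets only one of $G_0$, $G_1$. Put $f_x=Nh(x/N)$. For large $N$ and every $y\in Q\cap G$, the affine function
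\[
a_y(x)=Nh(y)+\nabla h(y)\cdot(x-Ny)
\]
is within $1$ of $f$ on the block and its neighbours.

At all sites of $\Omega_N$ outside the active blocks, restrict $\phi_x$ to $[f_x,f_x+L]$. These intervals have mass at least one. At most $C(\eta+1/\ell)N^d$ of the bonds in $H_{\Omega_N}$ meet no active block, and each of them has bounded energy. Given these heights, the integral factorizes over the active blocks. In each of them we restrict to $|\phi-a_y|\le R$ and apply Lemma \ref{lem:block}. If $y\in G_0$, then $a_y=0$ and the block contributes at least $\exp(-\ell^ds_\ell-C\ell^{d-1/p})$. If $y\in G_1$, all heights in the block lie in $T$ and have modulus of order $N$. Hence $\mu\ge e^{-\eta}\lambda$ there, and the block contributes at least
\[
\exp\bigl(-\ell^d\sigma_\ell(\nabla h(y))-\eta\ell^d-C\ell^{d-1/p}\bigr).
\]
We choose $y$ so that $\sigma_\ell(\nabla h(y))$ does not exceed its mean over $Q\cap G$. All the configurations considered satisfy $\sup_B|h^N-h|=O(1/N)$. Since $\sigma_\ell(\nabla h)$ and $s_\ell$ are bounded, multiplying the contributions gives the claim up to an error $C\eta$. Now let $\eta\to0$.
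\end{proof}

\begin{theorem}\label{thm:sigma}
The limits $\sigma(u)=\lim_\ell\sigma_\ell(u)$ and $s=\lim_\ell s_\ell$ exist. The function $\sigma$ is even and convex, and
\[
\tau:=\sigma(0)-s\ge0 .
\]
Furthermore $c|u|^p-C\le\sigma(u)\le C(1+|u|^p)$. If $p=1$, then $\sigma(tu)/t\to\beta|u|_1$ as $t\to\infty$, where $|u|_1=\sum_i|u_i|$.
\end{theorem}

\begin{proof}
Let $\Omega=(0,1)^d$, so that $\Omega_N=\Lambda_{N-1}$. Proposition \ref{prop:lower} with $\mu=\lambda$ and $g=h=u\cdot y$ gives $\limsup_N\sigma_N(u)\le\sigma_\ell(u)+C\ell^{-1/p}$ for every $\ell$. Hence $\sigma_\ell(u)$ converges. The choice $g=h=0$ shows in the same way that $s_\ell$ converges. By dominated convergence, Proposition \ref{prop:lower} now holds for every domain with $\sigma,s$ in place of $\sigma_\ell,s_\ell$ and without the error term.

Take again $\mu=\lambda$ and $g=u\cdot y$, and let $h=g+\zeta$ with $\zeta$ Lipschitz and zero outside the unit cube. We obtain $\sigma(u)\le\int_\Omega\sigma(u+\nabla\zeta)\,dy$. Thus $\sigma$ is a locally bounded, Borel and quasiconvex integrand for scalar functions, and is therefore convex \cite[Theorem 5.3]{Da}. It is even because $V$ is.

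For general $\mu$, take $g=0$ and $h=t\dist(\cdot,\Omega^c)$. Letting $t\downarrow0$ gives $s\le\sigma(0)$. The remaining statements follow from \eqref{growth}.
\end{proof}

The \emph{partial wetting regime} is defined by $\tau>0$. Pinning all sites shows that $s\le dV(0)-\log\mu(\{0\})$, so it contains all sufficiently strong $\delta$-pinnings. For the harmonic crystal without a wall it contains every $\epsilon>0$, see \cite{BCF,FS}.

\section{Sharp-interface limit via large deviations}

Let $\A$ be the set of functions $h:B\to T$ with $h=g$ outside $\Omega$ that belong to $W^{1,p}(B)$ if $p>1$, and to $BV(B)$ if $p=1$. We write $Dh=\nabla h\,dy+D^sh$ and $|Dh|_1=\sum_i|D_ih|$. The sharp-interface energy is
\begin{equation}\label{Sigma}
\Sigma(h)=\int_\Omega\sigma(\nabla h)\,dy+\beta|D^sh|_1(\overline\Omega)-\tau|\Omega\cap\{h=0\}|\qquad\text{for }h\in\A,
\end{equation}
and $\Sigma=\infty$ on $L^p(B)\setminus\A$. The middle term is absent for $p>1$.

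\subsection{Recovery sequence and lower bound}

\begin{proposition}\label{prop:recovery}
For every $h\in\A$ there are Lipschitz functions $h_k\in\A$ with $\|h_k-h\|\to0$ and $\limsup_k\Sigma(h_k)\le\Sigma(h)$. Consequently, for all $\kappa>0$,
\begin{equation}\label{LB}
\liminf_{N\to\infty}N^{-d}\log Z_N(\|h^N-h\|<\kappa)\ge-\Sigma(h).
\end{equation}
\end{proposition}

\begin{proof}
There are $f_k\in g+C_c^\infty(\Omega)$ with $\|f_k-h\|\to0$ and
\[
\int_\Omega\sigma(\nabla f_k)\,dy\to\int_\Omega\sigma(\nabla h)\,dy+\beta|D^sh|_1(\overline\Omega).
\]
For $p>1$ we approximate in $W^{1,p}$. For $p=1$ one can choose $f_k$ so that $\int_B\sqrt{1+|\nabla f_k|^2}$ converges to $\int_B\sqrt{1+|Dh|^2}$ \cite[Lemma B.2]{Bi}. The convergence above then follows from Reshetnyak's continuity theorem \cite[Theorem 2.39]{AFP} and Theorem \ref{thm:sigma}.

Choose $\delta_k\to0$ with $\|f_k-h\|/\delta_k\to0$ and put $\psi_k=\min\{\delta_k,\dist(\cdot,\Omega^c)\}$. With $t_\pm=\max\{\pm t,0\}$, define
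\[
h_k=(f_k-\psi_k)_+-(f_k+\psi_k)_-\quad\text{if }T=\R,\qquad h_k=(f_k-\psi_k)_+\quad\text{if }T=[0,\infty).
\]
Then $h_k\in\A$ and $h_k\to h$. Let $\Gamma_k=\{y\in\Omega:\dist(y,\Omega^c)\le\delta_k\}$, so that $|\Gamma_k|\to0$. Outside $\Gamma_k$ the gradient $\nabla h_k$ is either $\nabla f_k$ or zero, and $\sigma$ is minimal at zero. On $\Gamma_k$, convexity and the growth of $\sigma$ give $\sigma(\nabla h_k)\le\sigma(\nabla f_k)+C(1+|\nabla f_k|^{p-1})$. By H\"older's inequality, $\int_\Omega\sigma(\nabla h_k)\le\int_\Omega\sigma(\nabla f_k)+o(1)$. Finally,
\[
|\Omega\cap\{h=0\}\cap\{h_k\ne0\}|\le|\Gamma_k|+\delta_k^{-p}\|f_k-h\|^p\to0 .
\]
Since $\tau\ge0$, the first claim follows. Applying Proposition \ref{prop:lower} to $h_k$ and letting $\ell\to\infty$ and then $k\to\infty$ gives \eqref{LB}.
\end{proof}

\subsection{Upper bound}

We first estimate the weight of an almost affine configuration in a cube, with no boundary condition. Put
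\[
\mathcal N(a,\kappa)=\Bigl\{\phi:\sum_{x\in\Lambda_\ell}|\phi_x-a(x)|^p\le\kappa^p\ell^{d+p}\Bigr\},\qquad F^m_\ell(a,\kappa)=\int_{\mathcal N(a,\kappa)}e^{-H^\circ_{\Lambda_\ell}}\,dm^{\Lambda_\ell}.
\]
Parts (ii) and (iii) of the next lemma describe dry and wet cubes, respectively.

\begin{lemma}\label{lem:cube}
Given $M,\eta>0$ there is $\kappa>0$ such that for all large $\ell$, uniformly over affine $a$ with $|\nabla a|\le M$,
\begin{itemize}
\item[(i)] $\ell^{-d}\log F^\lambda_\ell(a,\kappa)\le-\sigma_\ell(\nabla a)+\eta$,
\item[(ii)] $\ell^{-d}\log F^\mu_\ell(0,\kappa)\le-s+\eta$,
\item[(iii)] $\ell^{-d}\log F^\mu_\ell(a,\kappa)\le-\sigma_\ell(\nabla a)+\eta$, provided that $|a|\ge\ell$ on $\Lambda_\ell$.
\end{itemize}
\end{lemma}

\begin{proof}
We may take $\kappa\le1$. On $\mathcal N(a,\kappa)$ the height at any one site is confined to an interval of length $2\ell^{1+d/p}$. Apply Lemma \ref{lem:basic}(a) to the remaining sites. For $K=K(M)$ large, the configurations with $H^\circ_{\Lambda_\ell}>K\ell^d$ are then negligible in all three estimates, and we discard them.

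\emph{Changing the boundary values.} We prove (i) and (ii) together, with $a=0$ if $m=\mu$. Fix an integer $n\ge5$ and let $w=\lfloor\ell/n^2\rfloor$. Let $\rho(x)$ be the distance in the maximum norm from $x$ to $\Z^d\setminus\Lambda_\ell$. For $1\le j\le n$ define the shell and the core
\[
S_j=\{jw<\rho\le(j+1)w\},\qquad C_j=\{\rho>(j+1)w\}.
\]
Note that $|\Lambda_\ell\setminus C_j|\le4d\ell^d/n$. Let $Y_j(\phi|_{C_j})$ be the partition function in $\Lambda_\ell\setminus C_j$ with boundary values $\phi$ on $C_j$ and $a$ outside $\Lambda_\ell$. Then
\begin{equation}\label{core}
Z^m_\ell(a)=\int Y_j\,e^{-H^\circ_{C_j}}\,dm^{C_j}.
\end{equation}

For each of our configurations $\phi$ there is a $j$ such that the bonds meeting $S_j$ carry energy at most $2K\ell^d/n$. For this $j$ put
\[
\theta=\min\{1,(\rho/w-j)_+\},\qquad\psi=\theta\phi+(1-\theta)a .
\]
Then $\psi=\phi$ on $C_j$ and $\psi=a$ on $\{\rho\le jw\}$. On a bond $xx'$ meeting $S_j$,
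\[
|\psi_x-\psi_{x'}|\le|\phi_x-\phi_{x'}|+M+|\phi_x-a(x)|/w .
\]
If $m=\mu$, then $\psi=\theta\phi$ takes values in $T$. Restrict the integration variables in $Y_j$ to the intervals $[\psi_x,\psi_x+L]$, which have mass at least one. By \eqref{V} and the definition of $\mathcal N(a,\kappa)$ we get
\[
Y_j(\phi|_{C_j})\ge e^{-\delta\ell^d},\qquad\delta=C(M)\bigl(1/n+\kappa^pn^{2p}\bigr).
\]
Thus $1\le e^{\delta\ell^d}\sum_jY_j(\phi|_{C_j})$ on all our configurations. We insert this into the integral and, in the $j$-th term, integrate out the heights in $\Lambda_\ell\setminus C_j$ by Lemma \ref{lem:basic}(a). By \eqref{core} the result is at most
\[
n\,e^{\delta\ell^d}\,b_1^{4d\ell^d/n}\,Z^m_\ell(a).
\]
Choosing first $n$ large and then $\kappa$ small, and using Lemma \ref{lem:block}, gives (i) and (ii).

\emph{Removing the contacts.} For (iii), choose $t_1$ such that $\mu\le e^{\eta/3}\lambda$ on $\{|t|>t_1\}$. Let $A=\{x\in\Lambda_\ell:|\phi_x|\le t_1\}$. If $\ell\ge2t_1$, then $|\phi_x-a(x)|\ge\ell/2$ on $A$, and Chebyshev's inequality gives
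\[
|A|\le(2\kappa)^p\ell^d .
\]
Fix $A$ and replace the heights on $A$ by arbitrary values in $[0,1)\cap S$, a set of $\lambda$-measure one. For large $\ell$ the new configuration lies in $\mathcal N(a,2\kappa)$. By Lemma \ref{lem:basic}(b) the energy changes by at most $C\kappa\ell^d$, with $C=C(M,t_1)$. Averaging over the new values and integrating out the old ones, we see that the configurations with this $A$ contribute at most
\[
e^{(\eta/3+C\kappa)\ell^d}\,\mu([-t_1,t_1])^{|A|}\,F^\lambda_\ell(a,2\kappa).
\]
The number of possible sets $A$ is at most $e^{\delta(\kappa)\ell^d}$, where $\delta(\kappa)\to0$ as $\kappa\to0$. So (iii) follows from (i), applied with $\eta/3$, once $\kappa$ is small.
\end{proof}

\begin{proposition}\label{prop:upper}
For every $h\in\A$,
\[
\lim_{\kappa'\downarrow0}\limsup_{N\to\infty}N^{-d}\log Z_N(\|h^N-h\|<\kappa')\le-\Sigma(h).
\]
\end{proposition}

\begin{proof}
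Put $f=\sigma(\nabla h)-\tau1_{\{h=0\}}\in L^1(\Omega)$. Fix $\eta\in(0,1)$ and a much smaller $\eta'>0$. Choose $M$ with $|\Omega\cap\{|\nabla h|>M\}|<\eta'/2$, and let $\kappa$ be given by Lemma \ref{lem:cube}.

Almost every $y\in\Omega$ is a Lebesgue point of $f$, is a point of density zero for $D^sh$, and satisfies either $h(y)\neq0$ or $h(y)=0$, $\nabla h(y)=0$. Moreover, at almost every $y$ the first order Taylor polynomial of $h$ approximates $h$ up to $o(r^{1+d/p})$ in $L^p$ of the cube of side $r$ centred at $y$, see \cite[Theorem 3.4.2]{Zi} and \cite[Theorem 3.83]{AFP}. By Vitali's covering theorem there are finitely many disjoint closed cubes $Q_j\subset\Omega$, with centres $y_j$, sides $r_j$ and Taylor polynomials $a_j$, such that $|\Omega\setminus\bigcup_jQ_j|\le\eta'$ and
\begin{gather*}
|\nabla a_j|\le M,\qquad\|h-a_j\|_{L^p(Q_j)}\le\tfrac\kappa2r_j^{1+d/p},\qquad\text{either }a_j=0\text{ or }|a_j|\ge2r_j\text{ on }Q_j,\\
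|Q_j|f(y_j)\ge\int_{Q_j}f\,dy-\eta|Q_j|,\qquad|D^sh|_1(Q_j)\le\eta|Q_j| .
\end{gather*}
Choose lattice cubes $\Lambda^j$, of side $\ell_j$ with $\ell_j/N\to r_j$, whose rescaled cells lie in $Q_j$. If $\kappa'$ is small and $N$ is large, then $\|h^N-h\|<\kappa'$ forces $\phi|_{\Lambda^j}\in\mathcal N(Na_j(\cdot/N),\kappa)$ for every $j$. By Lemma \ref{lem:cube}(ii) and (iii), the cube $\Lambda^j$ has weight at most $\exp(-\ell_j^d(f(y_j)-2\eta))$.

At most $2\eta'N^d$ sites of $\Omega_N$ remain. We integrate them out by Lemma \ref{lem:basic}(a), using the energy $H'$ of those bonds of $H_{\Omega_N}$ that are not inside any $\Lambda^j$. This gives
\begin{equation}\label{bulk}
\limsup_NN^{-d}\log Z_N(\|h^N-h\|<\kappa')\le-\int_{\bigcup_jQ_j}f\,dy+3\eta|\Omega|+2\eta'\log b_1 .
\end{equation}
For $p>1$ the proof is completed by letting $\eta'\to0$ and then $\eta\to0$.

For $p=1$ we extract the singular part from $H'$. Let $\Omega'\subset B$ be a neighbourhood of $\overline\Omega$ with $|\overline{\Omega'}\setminus\Omega|\le\eta$, and put $O=\Omega'\setminus\bigcup_jQ_j$. Then $|Dh|_1(O)\ge|D^sh|_1(\overline\Omega)-\eta|\Omega|$. The jumps of $h^N$ in $O$ come from bonds of $H'$, or from bonds outside $\Omega_N$, which contribute at most $C\eta$. The total variation on the open set $O$ is lower semicontinuous in $L^1$. For small $\kappa'$ and large $N$ the bonds of $H'$ therefore satisfy
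\[
\sum|\phi_x-\phi_{x'}|\ge N^d\bigl(|D^sh|_1(\overline\Omega)-C\eta\bigr).
\]
There are at most $C\eta'N^d$ of these bonds, and $V(t)\ge(1-\eta)\beta|t|-C_\eta$. Hence
\[
H'\ge\eta H'+N^d\bigl((1-\eta)^2\beta|D^sh|_1(\overline\Omega)-C\eta-C_\eta\eta'\bigr).
\]
We use only $\eta H'$ to integrate out the remaining sites. This replaces $b_1$ by $b_\eta$ in \eqref{bulk} and subtracts the last bracket from its right-hand side. We conclude as before.
\end{proof}

\begin{theorem}[Large deviation principle]\label{thm:ldp}
The sublevel sets of $\Sigma$ are compact in $L^p(B)$. For every open set $\mathcal O$ and every closed set $\mathcal F$ in $L^p(B)$,
\[
\liminf_{N\to\infty}N^{-d}\log Z_N(h^N\in\mathcal O)\ge-\inf_{\mathcal O}\Sigma,\qquad
\limsup_{N\to\infty}N^{-d}\log Z_N(h^N\in\mathcal F)\le-\inf_{\mathcal F}\Sigma .
\]
In particular, under $P_N$ the profiles $h^N$ satisfy a large deviation principle with speed $N^d$ and good rate functional $\Sigma-\min\Sigma$.
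\end{theorem}

\begin{proof}
The lower bound is \eqref{LB}. By Lemma \ref{lem:basic}(a),
\begin{equation}\label{tight}
Z_N(H_{\Omega_N}>KN^d)\le e^{(C-K/2)N^d}.
\end{equation}
Consider configurations with $H_{\Omega_N}\le KN^d$ along a sequence $N\to\infty$. The multilinear interpolations of their profiles are bounded in $W^{1,p}(B)$ and differ from $h^N$ by $O(1/N)$ in $L^p(B)$. Hence a subsequence of the $h^N$ converges to an element of $\A$. By a diagonal argument, the set $\mathcal C_K\subset\A$ of all such limits is compact.

Given $\eta>0$, Proposition \ref{prop:upper} allows us to cover $\mathcal F\cap\mathcal C_K$ by finitely many open balls, each of weight at most $\exp(-N^d(\inf_{\mathcal F}\Sigma-\eta))$ for large $N$. For large $N$ these balls contain every $h^N\in\mathcal F$ of energy at most $KN^d$. Together with \eqref{tight}, this gives the upper bound as $\eta\to0$ and $K\to\infty$.

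By \eqref{LB} and Proposition \ref{prop:upper}, $\Sigma$ is lower semicontinuous on $\A$. If $h\notin\mathcal C_K$, then for large $N$ some ball around $h$ contains no profile of energy at most $KN^d$. So $\Sigma(h)\ge K/2-C$ by \eqref{LB} and \eqref{tight}. Each sublevel set is therefore a closed subset of some $\mathcal C_K$.
\end{proof}

\subsection{The wetted region}

Convergence in $L^p$ does not distinguish a dry region from a film whose thickness is large but $o(N)$. To exclude such films we show that the whole free energy $\tau$ comes from sites of bounded height. For a class of real-valued fields, pathwise localization in the partial wetting regime was proved by Velenik \cite{Ve2} using reflection positivity.

Let $x_0=(1,\dots,1)$ and define the partition function with free boundary conditions
\[
\Xi_k^m=\sup_{c\in\R}\int_{\{\phi_{x_0}\in[c,c+1]\}}e^{-H^\circ_{\Lambda_k}}\,dm^{\Lambda_k}.
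\]

\begin{lemma}\label{lem:free}
We have $\limsup_kk^{-d}\log\Xi^\mu_k\le-s$ and $\limsup_kk^{-d}\log\Xi^\lambda_k\le-\sigma(0)$.
\end{lemma}

\begin{proof}
The second bound is the case $\mu=\lambda$ of the first. Pass to a subsequence that realizes the upper limit, and for each $k$ choose a nearly optimal $c$. By Lemma \ref{lem:basic}(a) we may discard configurations with $H^\circ_{\Lambda_k}>Kk^d$, for a large $K$. For the others, the mean of $\phi/k$ lies in one of polynomially many unit intervals. It suffices to keep the interval $[c_k,c_k+1]$ of largest weight. Along a further subsequence either $|c_k|\to\infty$, or $c_k$ is bounded, in which case we redefine $c_k=0$.

By Poincar\'e's inequality, the step functions on the unit cube with values $\phi_x/k-c_k$ have convergent subsequences in $L^p$, with limits $h$ in $W^{1,p}$ or $BV$. By the covering argument in the proof of Theorem \ref{thm:ldp}, it suffices to bound the weight of a small ball around each such $h$. For this we repeat the proof of \eqref{bulk}. It does not need boundary values, because the remaining sites are connected to the cubes $\Lambda^j$. If $c_k=0$, the resulting exponent is $-\int f$, up to an arbitrarily small error. If $|c_k|\to\infty$, every cube eventually falls under Lemma \ref{lem:cube}(iii), and the exponent is $-\int\sigma(\nabla h)$. Both are at most $-s$.
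\end{proof}

For $t>0$ let $\mu^t=\exp(-\tau1_{[-t,t]})\,\mu$. This measure again satisfies \eqref{mu}. We denote the corresponding values of $s$ and $\tau$ by $s^t$ and $\tau^t$.

\begin{proposition}\label{prop:tau}
We have $\tau^t\to0$ as $t\to\infty$.
\end{proposition}

\begin{proof}
Split $\Lambda_{nk}$ into $n^d$ translates of $\Lambda_k$. Keep the bonds inside these blocks, and for each block keep the bond that joins its corner $x_0$ to $x_0-e_1$. Integrate the blocks in each row from the last to the first. Each gives a factor of at most $C_1\Xi_k^{\mu^t}$, where
\[
C_1=\sup_{t'\in\R}\sum_{c\in\Z}\sup_{r\in[c,c+1]}e^{-V(r-t')}<\infty .
\]
Letting $n\to\infty$, we get $-s^t\le k^{-d}\log(C_1\Xi^{\mu^t}_k)$ for every $k$.

Given $\eta>0$, use Lemma \ref{lem:free} to fix $k$ with
\[
\log(2C_1)\le\eta k^d,\qquad\Xi_k^\mu\le e^{-k^d(s-\eta)},\qquad\Xi^\lambda_k\le e^{-k^d(\sigma(0)-\eta)}.
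\]
Since $\mu^t\le\mu$, there is $R$, independent of $t$ and $c$, such that configurations of oscillation larger than $R$ contribute at most $e^{-k^d\sigma(0)}$ to the integral defining $\Xi_k^{\mu^t}$. Consider the other configurations. If $|c|\le t-R-1$, all heights lie in $[-t,t]$, and their weight is at most $e^{-\tau k^d}\Xi^\mu_k$. Otherwise all heights have modulus at least $t-2R-2$, and for large $t$ their weight is at most $e^{\eta k^d}\Xi^\lambda_k$. Thus $\Xi^{\mu^t}_k\le2e^{-k^d(\sigma(0)-2\eta)}$. It follows that $0\le\tau^t=\sigma(0)-s^t\le3\eta$ for large $t$.
\end{proof}

Fix any sequence $t_N\to\infty$ with $t_N/N\to0$, and define the microscopic wetted region
\[
\omega_N=\{y\in\Omega:|\phi_{\lfloor Ny\rfloor}|>t_N\}.
\]

\begin{corollary}\label{cor:wet}
Let $\tau>0$, $h\in\A$ and $\omega=\Omega\cap\{h\ne0\}$. For every $\delta>0$ and all small $\kappa>0$,
\[
\limsup_{N\to\infty}N^{-d}\log Z_N\bigl(\|h^N-h\|<\kappa,\ |\omega_N\triangle\omega|\ge\delta\bigr)\le-\Sigma(h)-\tau\delta/6 .
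\]
\end{corollary}

\begin{proof}
For small $\kappa$ and large $N$, Chebyshev's inequality gives $|\omega\setminus\omega_N|\le\delta/4$ whenever $\|h^N-h\|<\kappa$. On our event, therefore, $|\omega_N|\ge|\omega|+\delta/2$. For fixed $t$ and large $N$, at most $(|\Omega\setminus\omega|-\delta/3)N^d$ sites of $\Omega_N$ then have $|\phi_x|\le t$. The weight of the event is thus at most
\[
\exp\bigl(\tau N^d(|\Omega\setminus\omega|-\delta/3)\bigr)\,Z_N^{\mu^t}(\|h^N-h\|\le\kappa),
\]
where the superscript indicates the substrate measure.

Let $\Sigma_0$ be the functional \eqref{Sigma} for $\mu=\lambda$. It is lower semicontinuous, and $\Sigma_0(h)=\Sigma(h)+\tau|\Omega\setminus\omega|$. The functional for $\mu^t$ is at least $\Sigma_0-\tau^t|\Omega|$. Choose $\kappa$ so small that $\Sigma_0\ge\Sigma_0(h)-\tau\delta/12$ on the closed ball. By Proposition \ref{prop:tau}, choose $t$ so large that $\tau^t|\Omega|\le\tau\delta/12$. The claim now follows from Theorem \ref{thm:ldp} for $\mu^t$.
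\end{proof}

\section{Droplet shapes and contact angles}

From now on $g=0$ and $\tau>0$. For $h\in\A$ we write
\[
J(h)=\Sigma(h)-s|\Omega|=\int_{\{h\ne0\}}\bigl(\sigma(\nabla h)-s\bigr)\,dy+\beta|D^sh|_1(\R^d),
\]
and we note that $\sigma-s\ge\tau$. Define
\begin{equation}\label{wint}
w(y)=\inf_{u\in\R^d}\bigl(\sigma(u)-s+y\cdot u\bigr),\qquad W=\{(y,z)\in\R^{d+1}:0\le z\le w(y)\}.
\end{equation}
The function $w$ is concave and upper semicontinuous, with $w(0)=\tau$ and $w(y)\le C-|y|$. By Theorem \ref{thm:sigma} it is finite everywhere if $p>1$. If $p=1$, the interior of $\{w>-\infty\}$ is the cube $(-\beta,\beta)^d$. Hence $W$ is a compact convex set with nonempty interior. It is the Winterbottom shape, that is, the Wulff shape of $\sigma$ cut off at depth $\tau$ below its top. The droplet of volume $v>0$ is
\[
w_v(y)=\rho\,w_+(y/\rho),\qquad\rho=(v/|W|)^{1/(d+1)} .
\]
Let $\mathcal M_v$ be the set of translates $w_v(\cdot-y_0)$ that vanish a.e.\ outside $\Omega$. We assume that $\mathcal M_v$ is not empty, which is the case for all sufficiently small $v$.

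\subsection{Existence and uniqueness of the droplet}

In place of the symmetric rearrangement in \cite{JHKPW} we use the Wulff inequality for the body $W$, in the spirit of Koteck\'y \& Pfister \cite{KP}. For a set $E\subset\R^{d+1}$ of finite perimeter with $0<|E|<\infty$ it states that
\begin{equation}\label{wulff}
P_W(E):=\int_{\partial^*E}\,\sup_{\xi\in W}\xi\cdot\nu_E\,d\mathcal H^d\ \ge\ (d+1)|W|^{\frac1{d+1}}|E|^{\frac d{d+1}} .
\end{equation}
Equality holds only if $E$ is, up to a null set, a translate of a dilate of $W$ \cite{FM1,FMP}. The functional $P_W$ is unchanged when $W$ is translated, and it is lower semicontinuous under convergence in measure.

\begin{proposition}\label{prop:min}
The set of minimizers of $\Sigma$ on $\{h\in\A:\int h\ge v\}$ is $\mathcal M_v$.
\end{proposition}

\begin{proof}
For $h\in\A$ let $E_h=\{(y,z):0<z<h(y)\}$. Suppose first that $h$ is Lipschitz. The base of $E_h$ contributes nothing to $P_W$. For $(y,z)\in W$ and $u\in\R^d$ we have $z-y\cdot u\le\sigma(u)-s$ by \eqref{wint}. So the graph contributes at most $\int_{\{h>0\}}(\sigma(\nabla h)-s)\,dy$. Thus $P_W(E_h)\le J(h)$. By Proposition \ref{prop:recovery} and lower semicontinuity this extends to all $h\in\A$. If $\int h\ge v$, then $|E_h|=\int h_+\ge v$, and \eqref{wulff} gives
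\begin{equation}\label{Jmin}
J(h)\ge(d+1)|W|^{\frac1{d+1}}v^{\frac d{d+1}}=(d+1)\rho^d|W| .
\end{equation}
Equality forces $\int h_+=v$, hence $h\ge0$. It also forces $E_h$ to be a translate of $\rho W$, and the translation is necessarily horizontal. So equality implies $h\in\mathcal M_v$.

Conversely, Legendre duality gives $\sigma(\nabla w)-s=w-y\cdot\nabla w$ a.e.\ on $\{w>0\}$. If $p>1$, then $w_+$ is Lipschitz. If $p=1$, the singular part of $Dw_+$ can only be a jump across the faces of $[-\beta,\beta]^d$, and there $\beta|D^sw_+|_1=-y\cdot D^sw_+$. In both cases an integration by parts yields
\[
J(w_+)=\int w_+\,dy-\int y\cdot dDw_+=(d+1)|W| .
\]
By scaling, every element of $\mathcal M_v$ gives equality in \eqref{Jmin}.
\end{proof}

\begin{theorem}[Winterbottom construction]\label{thm:drop}
Let $g=0$, $\tau>0$ and $\mathcal M_v\ne\emptyset$, and let $E_N=\{\sum_{x\in\Omega_N}\phi_x\ge vN^{d+1}\}$. For every $\delta>0$ there is $c>0$ such that for all large $N$
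\[
P_N\Bigl(\,\exists\,h\in\mathcal M_v:\ \|h^N-h\|<\delta\ \text{ and }\ |\omega_N\triangle\{h>0\}|<\delta\ \Big|\ E_N\Bigr)\ge1-e^{-cN^d}.
\]
\end{theorem}

\begin{proof}
For large $N$ we have $E_N=\{\int_Bh^N\ge v\}$. Let $\Sigma_v$ be the value of $\Sigma$ on $\mathcal M_v$. For $h\in\mathcal M_v$ and $\eta>0$, the function $(1+\eta)h$ lies in the open set $\{\int h>v\}$, and $\Sigma((1+\eta)h)\to\Sigma_v$ as $\eta\to0$. By Theorem \ref{thm:ldp},
\[
\liminf_NN^{-d}\log Z_N(E_N)\ge-\Sigma_v .
\]

The set $\mathcal M_v$ is compact. Cover it by finitely many open balls, with centres in $\mathcal M_v$ and radii less than $\delta$, to which Corollary \ref{cor:wet} applies. Within each ball, the configurations whose wetted region differs by at least $\delta$ from that of the centre have weight at most $\exp(-N^d(\Sigma_v+\tau\delta/6-o(1)))$.

The part of $\{\int h\ge v\}$ outside the balls is closed and disjoint from $\mathcal M_v$. By Proposition \ref{prop:min} and the compactness of sublevel sets, the infimum of $\Sigma$ on it is strictly larger than $\Sigma_v$. The upper bound in Theorem \ref{thm:ldp} completes the proof.
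\end{proof}

\begin{remark}\label{rem:gauss}
Let $S=\R$ and $V(t)=\gamma t^2/2$. The shift $\phi\mapsto\phi+u\cdot x$ shows that $\sigma(u)=\sigma(0)+\gamma|u|^2/2$. Then $w(y)=\tau-|y|^2/(2\gamma)$, and the droplet is a paraboloid cap with slope $\sqrt{2\tau/\gamma}$ at its edge. For $d=2$ and $\delta$-pinning this is the shape found in \cite{BI}.
\end{remark}

\subsection{Two layers and the Neumann triangle}

Consider two real-valued interfaces $\phi^1,\phi^2$ with tensions $\gamma_1,\gamma_2>0$, which vanish outside $\Omega_N$ and interact through their gap $\chi=\phi^2-\phi^1$. Their law is proportional to
\[
\exp\Bigl(-\sum_{xx'}\Bigl[\frac{\gamma_1}2(\phi^1_x-\phi^1_{x'})^2+\frac{\gamma_2}2(\phi^2_x-\phi^2_{x'})^2\Bigr]\Bigr)\prod_{x\in\Omega_N}d\phi^1_x\,\mu(d\chi_x),
\]
where the sum runs over the bonds meeting $\Omega_N$. Put $\gamma=\gamma_1\gamma_2/(\gamma_1+\gamma_2)$, and let $\tau$ and $\mathcal M_v$ be those of the single interface with $V(t)=\gamma t^2/2$.

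\begin{corollary}
Let $\tau>0$ and $\mathcal M_v\neq\emptyset$, and condition on $\sum_x\chi_x\ge vN^{d+1}$. Then the distance in $L^2(B)^2$ from the pair of rescaled profiles to the set of pairs
\[
h_1=-\frac{\gamma_2}{\gamma_1+\gamma_2}\,\zeta,\qquad h_2=\frac{\gamma_1}{\gamma_1+\gamma_2}\,\zeta,\qquad\zeta\in\mathcal M_v,
\]
tends to zero in probability. At the edge of the droplet the interior slopes satisfy
\[
\gamma_1\nabla h_1+\gamma_2\nabla h_2=0,\qquad\gamma_1|\nabla h_1|^2+\gamma_2|\nabla h_2|^2=2\tau .
\]
\end{corollary}

\begin{proof}
Let $\psi=(\gamma_1\phi^1+\gamma_2\phi^2)/(\gamma_1+\gamma_2)$. For fixed $\chi$, the map $\phi^1\mapsto\psi$ is a translation. The energy of a bond equals
\[
\frac{\gamma_1+\gamma_2}2(\psi_x-\psi_{x'})^2+\frac\gamma2(\chi_x-\chi_{x'})^2 .
\]
Hence $\psi$ and $\chi$ are independent, also after conditioning. The profile of $\psi$ tends to zero by Theorem \ref{thm:ldp} with $\mu=\lambda$, and Theorem \ref{thm:drop} applies to $\chi$. The slope relations follow from Remark \ref{rem:gauss}.
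\end{proof}

These are the lens and the Neumann triangle of \cite[Section 5]{JHKPW}, with the depth of the potential well replaced by the free energy $\tau$.

\section*{Discussion and Outlook}

We derived the sharp-interface energy of partial wetting as the large deviation rate functional of gradient interfaces on a substrate, in all dimensions and for real as well as integer heights. Apart from a boundary slope $\beta$ in the case of linear growth, which is itself determined by $\sigma$, the microscopic model enters only through $\sigma$ and the number $\tau$. Whenever $\tau>0$, the volume-constrained interface forms one Winterbottom droplet, and the microscopic wetted region is the base of that droplet. For general boundary values $g$, Theorem \ref{thm:ldp} shows that the profile concentrates on the minimizers of \eqref{Sigma}, which is a free boundary problem of Alt--Caffarelli type.

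Our estimates are of volume order. They do not determine the position of the droplet, and they do not decide between minimizers of equal energy, which is the finer question studied in \cite{BCF}. Interactions with a hard constraint on the increments are not covered either, because the change of boundary values in Lemma \ref{lem:cube} uses the finiteness of $V$. For two non-Gaussian layers the gap no longer decouples from the mean height, and a derivation of the Neumann triangle would have to treat the two fields together.

\end{document}
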